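\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\alg}{\mathcal{A}}
\newcommand{\df}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ex}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Virtually Loose Legendrians in Circle Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a prequantization circle bundle of dimension $2n+1\geq5$. This paper uses the Reeb chords that are shorter than a fiber to obstruct looseness of Legendrian submanifolds of $Y$. The obstruction extends Sabloff's low-energy algebra of a knot in a circle bundle. Unlike the full Chekanov-Eliashberg algebra, it can be non-zero for a Legendrian that becomes loose in a finite cover. As an application, for every $n\geq2$ there is a closed, hypertight, Stein fillable contact manifold containing a non-loose Legendrian $n$-sphere whose Chekanov-Eliashberg algebra is acyclic over the integers and for all twisted coefficients. A second application shows that Murphy's $h$-principle fails equivariantly for free cyclic actions on the standard sphere.
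\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Loose Legendrians}

A Legendrian submanifold of dimension at least two is loose if it contains a sufficiently thick zigzag.\footnote{Definitions are recalled in Section~\ref{sec:basics}.} Murphy proved that loose Legendrians are classified by their formal data \cite{murphy}, so it is a basic problem to recognize them. The standard test uses the Chekanov-Eliashberg differential graded algebra (DGA) \cite{chv,egh,ees-pxr}, which is acyclic for a loose Legendrian. Is the test complete? That is, if the algebra is acyclic for every choice of coefficients, must the Legendrian be loose?

For knots the analogous statement is false: Sivek found a knot that is not a stabilization and has acyclic DGA \cite{sivek}. In higher dimensions, the known failures of the test are repaired by changing the coefficients. The subflexible domains of Murphy and Siegel are detected by twisted coefficients \cite{murphy-siegel}, and the $P$-loose spheres of Lazarev and Sylvan are detected by choosing the right characteristic \cite{lazarev-sylvan}. Ekholm proposed counterexamples in $\rr^{2n+1}$ \cite{ekholm-nonloose}, but to the author's knowledge that claim was later withdrawn.

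Passing to a covering space does not repair anything, since acyclicity upstairs implies acyclicity downstairs. This suggests looking for a non-loose Legendrian that is \textbf{virtually loose}, meaning that its preimage in a finite cover has a loose chart. There are cheap examples in which the ambient manifold is responsible: by \cite{cmp}, the unknot in one of Gironella's tight, virtually overtwisted manifolds \cite{gironella} is one. The goal of this paper is to produce examples in rigid contact manifolds, where the Chekanov-Eliashberg algebra is classically defined, and so to answer the question above in the negative in every dimension.

\subsection{Low-Energy Contact Homology}

The idea comes from Sabloff's work on knots in circle bundles over surfaces \cite{sabloff}; see also \cite{licata-sabloff}. When the Reeb flow runs along the fibers, the DGA is filtered by the number of times that a chord winds around a fiber. The bottom level of the filtration is an invariant in its own right. The reason is that a chord cannot grow to the length of a fiber during an isotopy, because the rest of that fiber is also a chord and would shrink to a point.

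That reason does not depend on the dimension. Moreover, the bottom level lies below all closed Reeb orbits and all degenerate families of chords, so it is defined over any closed integral symplectic manifold without virtual techniques. The new observation is that it can be non-zero even though the unit dies one level higher. This leads to the main theorem.

\begin{thm}\label{thm:main}
For every $n\geq2$ there are a closed, hypertight, Stein fillable contact manifold $Y$ of dimension $2n+1$ and a Legendrian sphere $\Sigma\subset Y$ such that:
\begin{enumerate}
\item $\Sigma$ is not loose.
\item The preimage of $\Sigma$ in a double cover of $Y$ has a loose chart.
\item The Chekanov-Eliashberg algebra of $\Sigma$ is acyclic over $\zz_2$ and over $\zz[H_2(Y,\Sigma)]$, hence over every ring and with every twisting by $H_2(Y,\Sigma)$. The same holds for the algebra defined relative to a Stein filling.
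\end{enumerate}
\end{thm}

The first two properties occur over any base that is large enough.

\begin{thm}\label{thm:general}
For every $n\geq2$ there is a number $R_n$ with the following property. Let $Y\to M^{2n}$ be a contact circle bundle whose base contains a Darboux ball of radius $R_n$. Then $Y$ contains non-loose Legendrians $\Sigma\cong S^n$ and $K\cong S^1\times S^{n-1}$ whose preimages in every fiberwise cover of degree at least two have loose charts.
\end{thm}

\begin{cor}\label{cor:equivariant}
Let $n\geq2$, let $k$ be large, and let $\zz_k$ act on the standard contact $S^{2n+1}$ by scalars. There are two connected, invariant, loose Legendrians that are Legendrian isotopic and equivariantly formally isotopic, but not equivariantly Legendrian isotopic.
\end{cor}

Along the way, the Legendrian lift of any embedded Bohr-Sommerfeld Lagrangian is shown to be non-loose (Proposition~\ref{prop:bs}). The closest earlier result is Kilgore's non-squeezing theorem \cite{kilgore}, a Legendrian counterpart of \cite{ekp}. It treats lifts to $\rr^{2n}\times S^1$ of certain tori and of a resolved Whitney sphere, and it implies that they are not loose there; $K$ is a Legendrian of this kind. Kilgore's theorem does not cover spheres or closed ambient manifolds. Floer theories for lifts of monotone Lagrangians appear in \cite{drg-bs,bcsw,bkk}, and action-truncated DGAs are used systematically in \cite{drs}.

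Two limits of Theorem~\ref{thm:main} should be stated. It says nothing about Legendrians in $\rr^{2n+1}$. It also concerns the usual algebra, in which closed Reeb orbits are either absent or capped off in a filling, and not the larger SFT algebra that keeps non-contractible orbits as variables.

Section~\ref{sec:geom} describes Legendrians in circle bundles. Section~\ref{sec:defn} defines the low-energy algebra and states its two properties, Theorems~\ref{thm:invariance} and~\ref{thm:vanishing}. The results above are deduced from these in Section~\ref{sec:apps}. The proofs of the two properties are postponed to Sections~\ref{sec:invariance} and~\ref{sec:vanishing}.

\section{Geometry of Legendrians in Circle Bundles}\label{sec:geom}

\subsection{Basic Notions}\label{sec:basics}

A \textbf{contact circle bundle} is a principal $\rr/\zz$-bundle $\pi:Y\to M$ over a closed symplectic manifold $(M^{2n},\omega)$, together with a connection form $\alpha$ such that $d\alpha=\pi^*\omega$. The Reeb flow of $\alpha$ is the circle action, so the fibers have length $1$. If the Euler class is divisible by $m$, there is a \textbf{fiberwise cover} $\varpi:\tilde Y\to Y$ of degree $m$, and $(\tilde Y,\frac1m\varpi^*\alpha)$ is again a contact circle bundle. Over a Darboux ball $B(R)\subset\rr^{2n}$ of radius $R$, the bundle is $B(R)\times\rr/\zz$ with $\alpha=dz-p\,dq$, and the cover is $B(R)\times\rr/m\zz$.

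Let $C\subset\rr^3$ be a ball containing a Legendrian arc $\zeta$ whose front is a zigzag. A \textbf{loose chart} for a Legendrian $\Lambda$ of dimension $n\geq2$ is an open set $U$ such that $(U,U\cap\Lambda)$ is contactomorphic to
\[
\bigl(C\times\{|q|,|p|<\rho\},\ \zeta\times\{p=0\}\bigr)\subset\rr^3\times T^*\rr^{n-1},
\]
with $\rho^2$ large compared with the action of the zigzag; see \cite{murphy} for the constant. If $\Lambda$ is disconnected, $U$ thus misses all but one component. A connected Legendrian with a loose chart is \textbf{loose}. A unital DGA is \textbf{acyclic} if $1$ is a boundary. The following facts will be used.

\begin{thm}[Murphy \cite{murphy}; see also {\cite[Chapter 7]{ce}}]\label{thm:murphy}
Let $n\geq2$.
\begin{enumerate}
\item Formally isotopic closed loose Legendrians in a contact $(2n+1)$-manifold are Legendrian isotopic.
\item There is a Legendrian $\Delta\subset J^1\rr^n$ that has a loose chart, equals the zero section outside a compact set, and is joined to the zero section by a compactly supported formal isotopy.
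\item The Chekanov-Eliashberg algebra of a closed loose Legendrian in a $1$-jet space is acyclic over $\zz_2$, and over $\zz$ in the spin case.
\end{enumerate}
\end{thm}

Part (3) rests on the computation for stabilizations in \cite{ees-noniso}.

\subsection{Short Chords and Profiles}\label{sec:profiles}

Let $\Lambda\subset Y$ be a closed Legendrian. A Reeb chord $x$ of $\Lambda$ is \textbf{short} if its length $\ell(x)$ is less than $1$. A short chord has distinct endpoints, and the rest of its fiber is a short chord $x^*$ with
\begin{equation}\label{eqn:complement}
\ell(x)+\ell(x^*)=1.
\end{equation}
Call $\Lambda$ \textbf{generic} if the Lagrangian immersion $\pi|_\Lambda$ has only transverse double points. The short chords are then non-degenerate, and there are two over each double point. Any Legendrian has generic $C^\infty$-small perturbations.

\begin{lem}\label{lem:gap}
Let $\Lambda_t$, $t\in[0,1]$, be a Legendrian isotopy. There is $g>0$ such that every short chord of every Legendrian sufficiently $C^1$-close to some $\Lambda_t$ has length in $[g,1-g]$.
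\end{lem}

\begin{proof}
Each $\Lambda_t$ is embedded and nowhere tangent to the Reeb field, so the Reeb flow embeds $\Lambda_t\times[-g,g]$ in $Y$ for small $g$. This is a $C^1$-open condition and the family is compact, which gives the lower bound. The upper bound follows from (\ref{eqn:complement}).
\end{proof}

The examples below are symmetric under rotations of $q$. Polar coordinates, with $r=|q|$, identify $J^1(\rr^n\setminus0)$ with $J^1(0,\infty)\times T^*S^{n-1}$. The \textbf{spin} of a Legendrian curve in the first factor is its product with the zero section of the second. The front of the curve in the $(r,z)$-plane is the \textbf{profile} of the spin.

\begin{ex}
For $1\leq r\leq3$, set
\[
F(r)=\frac1\pi\int_1^r\sqrt{(s-1)(3-s)}\,ds.
\]
Since $F(3)=\frac12$, the graphs of $F$ and $-F$ in $(0,\infty)\times\rr/\zz$ meet in cusps at both $r=1$ and $r=3$. They form the front of a Legendrian lift of an ellipse of area $1$. Its spin is a Legendrian
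\[
K\cong S^1\times S^{n-1}\subset\rr^{2n}\times\rr/\zz.
\]
The projection of $K$ to $\rr^{2n}$ is injective, so $K$ has no short chords.
\end{ex}

\section{The Low-Energy Algebra}\label{sec:defn}

\subsection{Truncated Algebras}\label{sec:truncated}

This subsection recalls the standard holomorphic curve theory that is needed. Let $\beta$ be a contact form on a closed manifold $Y$, and let $\Lambda$ be a closed Legendrian. A number $L$ is \textbf{admissible} for $(\Lambda,\beta)$ if all chords of length at most $L$ are non-degenerate and no contractible closed Reeb orbit has period at most $L$. Let $\alg^{\leq L}(\Lambda,\beta)$ be the unital $\zz_2$-algebra freely generated by the chords of length at most $L$.

Contact forms are viewed as hypersurfaces in the symplectization $(\rr\times Y,d(e^s\alpha))$. An \textbf{exact cobordism} from $\Lambda_-$ to $\Lambda_+$ is an embedded Lagrangian $V$ with cylindrical negative and positive ends over $\Lambda_-$ and $\Lambda_+$, such that $e^s\alpha|_V$ has a primitive that vanishes on both ends.

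\begin{thm}[\cite{ekholm-rsft,ehk,dr-surgery}]\label{thm:sft}
\leavevmode
\begin{enumerate}
\item Let $L$ be admissible and let $J$ be a regular cylindrical almost complex structure. Count the $J$-holomorphic disks with boundary on $\rr\times\Lambda$, rigid up to translation, with a positive puncture at $x$ and negative punctures at $y_1,\dots,y_k$, to obtain the coefficient of $y_1\cdots y_k$ in $\df x$. This defines a differential on $\alg^{\leq L}(\Lambda,\beta)$, and $\sum\ell(y_i)<\ell(x)$ for every such disk.
\item Let $\beta_-<e^\delta\beta_+$, and let $V$ be an exact cobordism that is cylindrical below $\beta_-$ and above $e^\delta\beta_+$. Suppose that $L$ is admissible for $(\Lambda_+,\beta_+)$ and that $e^\delta L$ is admissible for $(\Lambda_-,\beta_-)$. For any regular cylindrical structures at the ends, counting rigid disks with boundary on $V$ defines a unital DGA map
\[
\Phi_V:\alg^{\leq L}(\Lambda_+,\beta_+)\to\alg^{\leq e^\delta L}(\Lambda_-,\beta_-).
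\]
\item Regularity can be achieved by a small perturbation of $J$ supported in $\rr\times O$, where $O\subset Y$ is any open set containing the chords in question and the projection of $V$.
\end{enumerate}
\end{thm}

Admissibility prevents holomorphic planes from breaking off in the compactness theorem \cite{behwz}; see \cite{ccd,drs} for the theory in closed contact manifolds. For spin Legendrians and cobordisms that are topological cylinders, the theorem also holds over $\zz$, with disks weighted by their homology classes \cite{ees-orient,karlsson}.

For disks in $J^1\rr^n$ whose boundary condition has a Maslov potential $\mu$, dimensions are computed from the grading
\begin{equation}\label{eqn:grading}
|x|=\mu(S_+)-\mu(S_-)+\operatorname{ind}(f_+-f_-)-1.
\end{equation}
Here $x$ runs from a sheet $S_-=\{z=f_-\}$ of the front up to a sheet $S_+=\{z=f_+\}$, and $\operatorname{ind}$ is the Morse index \cite{ees-noniso}. The disks counted by $\df$ have $|x|-\sum|y_i|=1$, and those counted by $\Phi_V$ have $|x|-\sum|y_i|=0$.

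\subsection{The Definition}

Let $(Y,\alpha)$ be a contact circle bundle. For a generic Legendrian $\Lambda$, every $L<1$ is admissible.

\begin{defn}
The \textbf{low-energy algebra} $\alg^0(\Lambda)$ is the DGA $\alg^{\leq L}(\Lambda,\alpha)$, where $L<1$ is at least the length of the longest short chord.
\end{defn}

When $n=1$, its generators are those of the sub-DGA $F^0\alg$ in \cite{sabloff}. Since $\df$ decreases length, $\alg^0$ sits inside the longer truncations. If it is acyclic then so are they, but the converse fails.

\subsection{A Simple Example}

This subsection is motivation and is not used in the proofs. Consider the lift of an embedded circle that bounds a disk of area $1$ in a large surface. There are no short chords, so $\alg^0=\zz_2$. The chords of length $1$ form a circle, which the Morse-Bott method of \cite{sabloff} replaces by a maximum and a minimum. The disk passes once through the minimum $d$, and the recipe of \cite{sabloff} gives $\df d=1$. Thus the unit survives at the bottom level and dies at the next. In a fiberwise double cover, the same chords are short, and the low-energy algebra itself becomes acyclic. The Legendrian $K$ is the spin of this example.

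\subsection{Invariance and Vanishing}

\begin{thm}\label{thm:invariance}
Let $\Lambda_0$ and $\Lambda_1$ be generic and Legendrian isotopic. For any choices of regular almost complex structures, there is a unital DGA map $\alg^0(\Lambda_1)\to\alg^0(\Lambda_0)$. In particular, whether $\alg^0$ is acyclic depends only on the Legendrian isotopy class.
\end{thm}

\begin{thm}\label{thm:vanishing}
If $n\geq2$ and a generic Legendrian $\Lambda$ has a loose chart, then $\alg^0(\Lambda)$ is acyclic.
\end{thm}

Both proofs, and the applications, use the following elementary lemma, which is proved in Section~\ref{sec:invariance}.

\begin{lem}\label{lem:trace}
Let $\psi_t$, $t\in[0,1]$, be a contact isotopy with Hamiltonian $h_t$, and let $X_\alpha$ be the Reeb field. If $\int_0^1\max|dh_t(X_\alpha)|\,dt<\delta/3$, then there is an exact cobordism from $\Lambda$ to $\psi_1(\Lambda)$, diffeomorphic to $\rr\times\Lambda$, that is cylindrical outside $[0,\delta]\times Y$.
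\end{lem}

\section{Applications}\label{sec:apps}

Throughout this section, $n\geq2$.

\subsection{Bohr-Sommerfeld Lagrangians}

\begin{prop}\label{prop:bs}
Let $\Lambda$ be a closed connected Legendrian in a contact circle bundle. If $\pi|_\Lambda$ is injective, then $\Lambda$ is not loose.
\end{prop}

\begin{proof}
There are no short chords, so $\alg^0(\Lambda)=\zz_2$ with zero differential. Apply Theorem~\ref{thm:vanishing}.
\end{proof}

In particular, $K$ is not loose in any contact circle bundle into which it is placed by a Darboux ball.

\subsection{The Sphere $\Sigma$}\label{sec:sphere}

The sphere is obtained from $K$ by a Legendrian ambient surgery \cite{dr-surgery,bst} along the inner cusp edge. Surgery on the flat disk $\{|q|\leq1\}$ would give an ordinary unknot, so a disk with a zigzag is used instead. This resembles the use of flexible handles in \cite{murphy-siegel,lazarev-sylvan}.

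\subsubsection{The Surgery Disk}

Fix a Legendrian arc $\sigma\subset J^1[0,2]$ whose front lies in $0\leq z\leq\frac18$, has no crossings, and consists of three branches:
\begin{itemize}
\item a top branch from $r=0$ to a right cusp at $r=\frac12$, which has height $\frac18$ for $r\leq\frac14$;
\item a middle branch from there to a left cusp at $(r,z)=(\frac14,\frac1{16})$;
\item a bottom branch from there to $r=2$, which has height $0$ for $r\geq\frac23$.
\end{itemize}
Apply the Legendrian neighborhood theorem to $\sigma$, relative to its ends, and spin the result. For some small $\eta$ this gives an embedding
\[
\iota:N=\{|q|<2,\ |p|<\eta,\ |z|<\eta\}\to\rr^{2n}\times\rr/\zz
\]
that preserves the contact form, commutes with rotations, and takes the zero section to the spin of $\sigma$. It is a vertical translation near $q=0$, it is the identity for $|q|\geq\frac34$, and it maps the part where $|q|\leq\frac34$ into $\{|q|<1\}$. So $K$ meets $\iota(N)$ only near its inner cusp edge, where $\iota$ is the identity.

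\subsubsection{The Surgery}

The function $a=(\frac32F)^{2/3}$ is smooth on $[1,2]$, with $a(1)=0$ and $a'>0$. For small $\eps>0$, choose smooth radial functions $a_0\leq a_1$ on $\{|q|\leq2\}$ such that:
\begin{enumerate}
\item $a_0=a$ for $r\geq1$, and $a_1=a$ for $r\geq1+\eps$;
\item $a_i'>0$ for $r>0$, and $a_i$ has a non-degenerate minimum at $q=0$;
\item $a_0(0)<0<a_1(0)$;
\item $|a_i|\leq C\eps$ and $|a_i'|\leq C$ for $r\leq1+\eps$, with $C$ independent of $\eps$.
\end{enumerate}
Put $f=\frac23a_1^{3/2}$. It equals $F$ for $r\geq1+\eps$, and its $1$-jet is $O(\sqrt\eps)$ for $r\leq1+\eps$.

\begin{defn}
Remove from $K$ the part over $|q|\leq1+\eps$, and insert the images under $\iota$ of the $1$-jets of $f$ and $-f$ over $|q|\leq1+\eps$. The result is the Legendrian $\Sigma$.
\end{defn}

For small $\eps$, it is embedded. It consists of two disks joined along the outer cusp edge, so it is a sphere. Over $q=0$ it has a non-degenerate chord $b$ of length $2f(0)$.

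\begin{lem}\label{lem:chords}
There is $g_0\in(0,\frac12)$ such that, for all small $\eps$, the only chord of $\Sigma$ of length at most $g_0$ is $b$.
\end{lem}

\begin{proof}
Let $U_0\subset\iota(N)$ be a compact neighborhood of $\iota(\{|q|\leq1,\ p=z=0\})$. Choose $g_0$ so that the Reeb flow for times in $[-g_0,g_0]$ keeps $U_0$ inside $\iota(N)$. For small $\eps$, $\Sigma$ and $K$ agree outside $U_0$. Since $K$ has no short chords, a chord of $\Sigma$ of length at most $g_0$ has an endpoint in $U_0$, and so it lies in $\iota(N)$. It then corresponds to a critical point of $f$, and the only one is $q=0$.
\end{proof}

The next lemma says that the surgery cobordism can be made arbitrarily short; compare \cite{sabloff-traynor}.

\begin{lem}\label{lem:cobordism}
Given $\delta>0$, for all small $\eps$ there is an exact cobordism $V$ from $K$ to $\Sigma$ that is cylindrical for $s\notin[0,\delta]$ and over $|q|\geq1+\eps$. It is obtained from the cylinder over $K$ by attaching one handle of index $n$.
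\end{lem}

\begin{proof}
Put $\tau=e^s$. Let $t(\tau)$ be a smooth function that equals $0$ for $\tau\leq1$, equals $1$ for $\tau\geq e^\delta$, and has $t'>0$ in between. Set
\[
A(q,\tau)=a_0+t(\tau)(a_1-a_0),\qquad G(q,\tau,x)=\tau\left(\tfrac13x^3-xA(q,\tau)\right).
\]
By (2) and (3), zero is a regular value of $x^2-A$. So $G$ is a generating family on $\rr^n\times(0,\infty)$, with fiber variable $x$. Identify the symplectization of $J^1\rr^n$ with the cotangent bundle of $\rr^n\times(0,\infty)$, taking $\tau p$ and $z$ as the coordinates dual to $q$ and $\tau$. Then $G$ generates the Lagrangian immersion of $\{x^2=A\}$ given by
\[
p=-x\,\nabla_qA,\qquad z=-x\left(\tfrac23x^2+\tau t'(\tau)(a_1-a_0)\right).
\]
The two points $\pm x\neq0$ over a given $(q,\tau)$ have non-zero and opposite values of $z$, so the immersion is an embedding. On it,
\[
\tau(dz-p\,dq)=d(\tau z-G),\qquad \tau z-G=-\tau^2x\,t'(\tau)(a_1-a_0).
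\]
This primitive vanishes for $\tau\notin[1,e^\delta]$ and for $|q|\geq1+\eps$. In those regions the Lagrangian is the cylinder over the front $z=\pm\frac23A^{3/2}$.

By (4), over $|q|\leq1+\eps$ both $p$ and $z$ tend to zero uniformly as $\eps\to0$ with $\delta$ fixed. For small $\eps$, this part therefore lies in $\rr\times N$. Apply $\iota$ to it and extend by the cylinder over the rest of $K$ to obtain $V$. The function $\tau$ has a single critical point on $V$, at $q=x=0$, and its index is $n$.
\end{proof}

Now fix $\delta$ with
\begin{equation}\label{eqn:delta}
e^{2\delta}(1-g_0/2)<1,
\end{equation}
and fix $\eps$ so that both lemmas hold and $\ell(b)<g_0/2$. None of these choices involves $Y$. Choose $R$ so that the projections of $\Sigma$ and $V$ to $\rr^{2n}$ lie in the open ball $B(R)$.

\subsubsection{The Sphere Is Not Loose}

\begin{prop}\label{prop:nonloose}
Suppose that the base of $Y$ contains a Darboux ball $B(R+3)$, and use it to place $\Sigma$ in $Y$. Then $\Sigma$ is not loose.
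\end{prop}

\begin{proof}
Let $\Sigma'$ be a small generic perturbation of $\Sigma$. The chord $b$ persists. By Lemma~\ref{lem:chords} and (\ref{eqn:complement}), all short chords of $\Sigma'$ other than $b$ and $b^*$ have length in $[g_0/2,1-g_0/2]$. Let $\alg'=\alg^{\leq1-g_0/2}(\Sigma',\alpha)$. Then $\alg^0(\Sigma')$ is obtained from $\alg'$ by adjoining the single generator $b^*$, and $\df b^*\in\alg'$.

Follow $V$ by the cobordism of Lemma~\ref{lem:trace}. This gives an exact cobordism $V'$ from $K$ to $\Sigma'$ that lies over $B(R)$ and is cylindrical for $s\notin[0,2\delta]$. Since $K$ has no short chords, (\ref{eqn:delta}) and Theorem~\ref{thm:sft} give a unital DGA map
\[
\Phi:\alg'\to\zz_2.
\]
It suffices to show that $\Phi(\df b^*)=0$. For then $\Phi$ extends to $\alg^0(\Sigma')$ by $\Phi(b^*)=0$, the unit is not a boundary, and Theorem~\ref{thm:vanishing} applies. The identity $\Phi(\df b^*)=0$ will follow from a grading argument.

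\emph{Step 1: All disks lie over $B(R+2)$.} By Theorem~\ref{thm:sft}(3), all almost complex structures may be taken to be the cylindrical lift of the standard one over the shell $B(R+2)\setminus B(R)$. Let $u$ be a disk counted by $\df$ or $\Phi$. The part of $u$ over the shell projects to a holomorphic curve in $\cc^n$, whose area is the integral of $d\alpha$ over that part.

This area is less than $1$. For $\df$, it is at most the length of the positive chord. For $\Phi$, let $\varphi(s)$ be $e^s$ on $[0,2\delta]$, extended by constants. The form $d(\varphi\alpha)$ is non-negative on $u$ and dominates $d\alpha$ over the shell. By exactness, its integral is at most $e^{2\delta}(1-g_0/2)<1$.

If $u$ crossed the shell, its projection would pass through the center of a unit ball in the shell and would have no boundary in that ball. Its area would then be at least $\pi$, a contradiction.

\emph{Step 2: The grading.} By Step 1, all disks lift to the cover $\rr^{2n}\times\rr$. The preimage $\hat K$ of $K$ is connected. Its sheets $z=j-F$ and $z=j+F$, for $j\in\zz$, carry the Maslov potential $2j$ and $2j+1$. The preimage of $V'$ is obtained from the cylinder over $\hat K$ by attaching handles of index $n\geq2$, so its Maslov class vanishes too. The potential therefore extends over it and induces a potential on the preimage of $\Sigma'$. Translation by $1$ raises all of these potentials by $2$, so (\ref{eqn:grading}) grades the chords of $\Sigma'$. The differential has degree $-1$, and $\Phi$ vanishes on generators of non-zero degree.

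\emph{Step 3: The degree of $b^*$.} The degree may be computed on $\Sigma$. The chord $b^*$ runs from the continuation of the sheet $z=F$ up to the continuation of the sheet $z=1-F$. Where $V$ is cylindrical, these sheets have potentials $1$ and $2$. On the way to $q=0$ both follow parallel copies of $\sigma$, so their potentials change by the same amount. Near $q=0$ the difference of their heights is $1-2f$, which has a non-degenerate maximum. Hence
\[
|b^*|=1+n-1=n.
\]
So $\df b^*$ has degree $n-1\neq0$, and $\Phi(\df b^*)=0$.
\end{proof}

\subsection{Looseness in Covers}

\begin{prop}\label{prop:cover}
For every $m\geq2$, the preimages of $K$ and of $\Sigma$ in $\rr^{2n}\times\rr/m\zz$ have loose charts. The charts lie over a ball whose radius does not depend on $m$.
\end{prop}

\begin{proof}
The isotopies below are symmetric under rotations, and are described by profiles in $[0,\infty)\times\rr/m\zz$. The first step is to reach the following configuration.

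\begin{quote}
$(*)$ The profile has a left cusp $\kappa$ at some radius $r_1$. The lower branch $e$ at $\kappa$ runs to the right cusp $\kappa'=(3,\frac12)$, where it is the upper branch. The lower branch $e'$ at $\kappa'$ is a graph over $[r_0,3]$ for some $r_0<r_1$. Prolong $e$ horizontally to the left of $\kappa$. Then the closed region $\Omega$ between $e'$ and the prolonged $e$ meets the profile only in $e\cup e'$.
\end{quote}

For $K$, take $\kappa=(1,1)$, and let $e$ and $e'$ be the graphs of $1-F$ and $F$. Since $m\geq2$, the left cusp $(1,0)$ is distinct from $\kappa$. Pull it to radius $\frac12$ by applying to its two branches an isotopy of the $r$-axis that is fixed for $r\geq2$. No crossings appear, and $(*)$ holds with $r_0=\frac34$.

For $\Sigma$, first deform $f$, through positive functions with small $1$-jets, until it is a small constant $c$ for $r\leq\frac34$. This is a Legendrian isotopy. Since $\iota$ commutes with the Reeb flow, the profile over $r\leq\frac34$ now consists of the pairs of translates $\sigma+j\pm c$, for $j\in\zz/m\zz$. Different pairs lie in disjoint horizontal strips.

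Apply to the pair $j=0$ alone an isotopy of the $r$-axis, supported in $(0,\frac34)$, that moves its cusps into $r<\frac18$. Since $m\geq2$, the pair $j=1$ does not move. Let $\kappa$ be the left cusp of $\sigma+1-c$, so that $r_1=\frac14$. Its lower branch $e$ is the lowest branch of the pair $j=1$, and it continues as the graph of $1-f$ and then of $1-F$. Let $e'$ be the upper branch of the pair $j=0$ over $r\geq\frac18$, which continues as the graph of $f$ and then of $F$. Over $[\frac18,\frac14)$, the pair $j=1$ lies at heights $\frac98\pm c$, above $\kappa$. Thus $(*)$ holds with $r_0=\frac18$.

Given $(*)$, choose a small rectangle centered at $\kappa$ that meets the profile only in the two branches at $\kappa$, both leaving through its right side. Slide $\kappa'$ along $e$ into the rectangle. At the same time, raise $e'$ inside $\Omega$, keeping its left end fixed, until it enters the rectangle through the left side. No crossings appear, so this is a Legendrian isotopy. The profile now meets the rectangle in a single zigzag.

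The part of the contact manifold over the rectangle is the product of a region of $J^1\rr$ with all of $T^*S^{n-1}$. The Legendrian meets it in the product of the zigzag and the zero section. As the cotangent fibers are unbounded, this contains a loose chart; see also \cite{drg-spin}. Pull the chart back by an ambient extension of the isotopy. The same compactly supported construction works for all $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take $R_n\geq R+3$ so large that $B(R_n)$ contains the projections of $K$ and of the charts of Proposition~\ref{prop:cover}. Then apply Propositions~\ref{prop:bs}, \ref{prop:nonloose}, and~\ref{prop:cover}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equivariant}]
The lens space $S^{2n+1}/\zz_k$ is a contact circle bundle over $\cc P^n$ in which lines have area $k$. For large $k$, Theorem~\ref{thm:general} applies. Let $K'$ be obtained from $K$ by inserting a small copy of the Legendrian $\Delta$ of Theorem~\ref{thm:murphy}(2). It is loose and formally isotopic to $K$. Since $K$ is not loose, the two are not Legendrian isotopic.

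Their preimages in $S^{2n+1}$ are connected, because $K$ contains a loop homotopic to the fiber. Both preimages are loose, and they are equivariantly formally isotopic. By Theorem~\ref{thm:murphy}(1) they are Legendrian isotopic. An equivariant isotopy would descend to one between $K$ and $K'$.
\end{proof}

\subsection{Acyclicity of the Full Algebra}

The chords of length $1$ are degenerate, so the contact form must be perturbed in order to go beyond $\alg^0$. The double cover makes it unnecessary to analyze this perturbation.

\begin{prop}\label{prop:acyclic}
Suppose that the fiber of $Y$ has infinite order in $\pi_1(Y)$. Suppose also that the preimage $\tilde\Lambda$ of $\Lambda$ in a fiberwise double cover $\varpi:\tilde Y\to Y$ has a loose chart. Let $\beta$ be a contact form for $\ker\alpha$ that is sufficiently $C^\infty$-close to $\alpha$ and for which the chords of $\Lambda$ are non-degenerate. Then $2$ is admissible and $\alg^{\leq2}(\Lambda,\beta)$ is acyclic. If $\Lambda$ is spin, this also holds over $\zz[H_2(Y,\Lambda)]$.
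\end{prop}

\begin{proof}
A closed orbit of $\beta$ of period at most $2$ is close to a simple or double fiber. It is therefore not contractible, so $2$ is admissible.

Write $\tilde\alpha$ and $\tilde\beta$ for the pulled-back forms. The fibers of $\tilde Y$ have $\tilde\alpha$-length $2$. By Lemma~\ref{lem:gap}, there is $g>0$ such that for every generic $\tilde\Lambda'$ near $\tilde\Lambda$,
\[
\alg^0(\tilde\Lambda')=\alg^{\leq2-g}(\tilde\Lambda',\tilde\alpha).
\]
This algebra is acyclic by Theorem~\ref{thm:vanishing}. Choose $\delta>0$ with $e^\delta(2-g)\leq2$. By Lemma~\ref{lem:trace}, $\tilde\Lambda'$ may be chosen so that there is an exact cobordism from $\tilde\Lambda$ to $\tilde\Lambda'$ that is cylindrical for $s\notin[\delta/3,2\delta/3]$.

Let $J$ be regular for $(\Lambda,\beta)$. Its pullback is regular for $(\tilde\Lambda,\tilde\beta)$, since a disk and its projection have the same linearized operator. If $\beta<e^{\delta/3}\alpha$, Theorem~\ref{thm:sft} gives a unital DGA map
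\[
\alg^0(\tilde\Lambda')\to\alg^{\leq2}(\tilde\Lambda,\tilde\beta).
\]

A disk with boundary punctures is simply connected. So, for each chord $x$ of $\tilde\Lambda$, every disk with positive puncture at $\varpi(x)$ has a unique lift with positive puncture at $x$. It follows that $x\mapsto\varpi(x)$ defines a unital DGA map
\[
\alg^{\leq2}(\tilde\Lambda,\tilde\beta)\to\alg^{\leq2}(\Lambda,\beta).
\]
A unital DGA that receives a unital map from an acyclic DGA is acyclic.

For the last statement, pull the spin structure and the homological weights back to $\tilde Y$, and carry them along the isotopies. Every cobordism used here and in Section~\ref{sec:invariance} is a topological cylinder, so all of the maps are defined with these coefficients. The disks that make the unit a boundary in Section~\ref{sec:vanishing} lie in a contractible chart, where the weights are trivial, and Theorem~\ref{thm:murphy}(3) holds over $\zz$.
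\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z$ be an abelian variety of complex dimension $n+1$, with a very ample line bundle $\mathcal L$. Let $M\subset Z$ be a smooth divisor of $\mathcal L^k$, where $k$ is even, and let $\omega$ be the restriction of a K\"ahler form in the class $k\,c_1(\mathcal L)$. Let $Y\to M$ be the contact circle bundle given by the normal bundle of $M$. It is the contact boundary of the Stein domain obtained by removing a tubular neighborhood of $M$ from $Z$ \cite{biran}. Since $k$ is even, it has a fiberwise double cover.

Because $\pi_2(Z)=0$, the class $[\omega]$ vanishes on $\pi_2(M)$. The homotopy sequence of the bundle shows that the fiber has infinite order in $\pi_1(Y)$. Thus $\alpha$ has no contractible closed orbits, and $Y$ is hypertight.

The Seshadri constants of the very ample bundle $\mathcal L|_M$ are at least $1$. Hence $(M,\omega)$ contains Darboux balls of every radius $\rho$ with $\pi\rho^2<k$ \cite[Section 5.1]{lazarsfeld}. For large $k$, Theorem~\ref{thm:general} supplies a sphere $\Sigma$ satisfying (1) and (2).

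The Chekanov-Eliashberg algebra of $\Sigma$ is the limit of the truncations $\alg^{\leq L}(\Sigma,\beta)$, where $L\to\infty$ and the non-degenerate forms $\beta$ approach $\alpha$. These contain $\alg^{\leq2}(\Sigma,\beta)$ as a unital sub-DGA, so they are acyclic by Proposition~\ref{prop:acyclic}.

The algebra relative to a Stein filling $X$ also counts disks with interior punctures that are capped off by planes in $X$ \cite{ekholm-lekili}. Since $\dim X\geq6$, the map $\pi_1(Y)\to\pi_1(X)$ is an isomorphism. No orbit of period at most $2$ bounds such a plane, so this algebra contains $\alg^{\leq2}(\Sigma,\beta)$ as well. This proves (3).
\end{proof}

\begin{rem}
Property (2) is stronger than property (3). It rules out detecting $\Sigma$ by any invariant that vanishes in the presence of a loose chart and whose vanishing descends along covers, whatever its coefficients. The low-energy algebra escapes because a fiberwise cover changes the meaning of ``short.''
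\end{rem}

\section{Proof of Invariance}\label{sec:invariance}

The cobordism traced out by a long isotopy may stretch a short chord past the length of a fiber, so it need not induce a map on $\alg^0$. The remedy is to cut the isotopy into small pieces. Lemma~\ref{lem:gap} restores the margin below length $1$ after each piece.

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
Let $\chi(s)\in[0,1]$ equal $0$ for $s\leq\delta/3$ and $1$ for $s\geq2\delta/3$. Let $\phi_t$ be the Hamiltonian flow of $H_t=\chi(s)e^sh_t$ on the symplectization. The $\partial_s$-component of its vector field $X_t$ is $-\chi\,dh_t(X_\alpha)$, so trajectories change $s$ by less than $\delta/3$.

Hence $\phi_1$ is the identity on $\{s\leq0\}$, and a trajectory that ends in $\{s\geq\delta\}$ is a trajectory of the lift of $\psi_t$. So $V=\phi_1(\rr\times\Lambda)$ is an embedded Lagrangian with the required ends. A primitive of $e^s\alpha|_V$ is obtained by integrating
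\[
e^s\alpha(X_t)-H_t=\chi'(s)e^sh_t
\]
along trajectories, and it vanishes on both ends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
Extend the isotopy $\Lambda_t$ to a contact isotopy of $Y$. Take $g$ from Lemma~\ref{lem:gap}, and choose $\delta>0$ with $e^\delta(1-g)<1$. Subdivide $[0,1]$ so finely that each piece satisfies the hypothesis of Lemma~\ref{lem:trace}. The hypothesis is open, so the Legendrians at the interior subdivision points may be perturbed to be generic. This gives generic Legendrians
\[
\Lambda_0=\Lambda^{(0)},\ \Lambda^{(1)},\ \dots,\ \Lambda^{(k)}=\Lambda_1,
\]
all of whose short chords have length at most $1-g$. It also gives exact cobordisms from $\Lambda^{(i)}$ to $\Lambda^{(i+1)}$ that are cylindrical for $s\notin[0,\delta]$.

Choose regular almost complex structures for the intermediate Legendrians. Both $1-g$ and $e^\delta(1-g)$ are admissible, so Theorem~\ref{thm:sft} gives unital DGA maps
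\[
\alg^0(\Lambda^{(i+1)})=\alg^{\leq1-g}(\Lambda^{(i+1)},\alpha)\longrightarrow\alg^{\leq e^\delta(1-g)}(\Lambda^{(i)},\alpha)=\alg^0(\Lambda^{(i)}).
\]
Their composition is the required map. Reversing the isotopy gives a map in the other direction, so one algebra is acyclic exactly when the other is.
\end{proof}

\section{Proof of Vanishing}\label{sec:vanishing}

It remains to prove Theorem~\ref{thm:vanishing}. The plan is to isotope $\Lambda$ so that it contains a tiny loose piece, and to compare the disks at that piece with disks in a $1$-jet space.

\subsection{Inserting a Small Loose Piece}

Let $\Lambda_0$ be the component of $\Lambda$ that meets the loose chart. Choose a point of $\Lambda_0$ that does not lie over a double point. Around its projection there is a Darboux ball $B(\rho)$ over which $\alpha=dz-p\,dq$ and $\Lambda=\{p=0,\ z=0\}$.

Take $\Delta$ as in Theorem~\ref{thm:murphy}(2), perturbed to be generic. Let $\Delta_\eps$ be its image under $(q,p,z)\mapsto(\eps q,\eps p,\eps^2z)$. For small $\eps$, replacing the sheet over $B(\rho)$ by $\Delta_\eps$ gives a generic Legendrian $\Lambda_\eps$. In the complement of $\Lambda\setminus\Lambda_0$, the modified component is loose and formally isotopic to $\Lambda_0$. Theorem~\ref{thm:murphy}(1), applied in that complement, shows that $\Lambda_\eps$ is Legendrian isotopic to $\Lambda$. By Theorem~\ref{thm:invariance}, it suffices to show that $\alg^0(\Lambda_\eps)$ is acyclic for one small $\eps$ and one regular $J$.

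Let $C$ exceed the lengths of all chords of $\Delta$. For small $\eps$, the chords of $\Lambda_\eps$ of length at most $C\eps^2$ are exactly those of $\Delta_\eps$. They generate a unital sub-DGA $\mathcal B\subset\alg^0(\Lambda_\eps)$.

\subsection{Comparison with a $1$-Jet Space}

Insert $\Delta_\eps$ in the same way into the zero section of $J^1T^n$, over a ball $B(\rho)\subset T^*T^n$. The result is a closed loose Legendrian $\Theta_\eps$ whose only chords are those of $\Delta_\eps$. Its algebra is acyclic by Theorem~\ref{thm:murphy}(3).

Choose a compatible almost complex structure on $\rr^{2n}$ that is standard outside a compact set and regular for the holomorphic polygons on the projection of $\Delta$ \cite{ees-pxr}. Rescale it by $\eps$, use it on both copies of $B(\rho)$, and extend it over $M$ and over $T^*T^n$. Lift these structures to cylindrical ones on the two symplectizations.

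In either manifold, a disk whose positive puncture is a chord of $\Delta_\eps$ projects to a holomorphic polygon of area at most $C\eps^2$. If the polygon left $B(\rho)$, it would pass through a point of radius $\rho/2$. On the ball of radius $\rho/4$ around that point, the complex structure is standard and the boundary condition is $\rr^n$. Monotonicity then bounds the area below by a constant independent of $\eps$. So for small $\eps$, all such disks lie over $B(\rho)$.

A disk in the symplectization of $B(\rho)\times\rr/\zz$ lifts to that of $B(\rho)\times\rr$. Its punctures are all chords of $\Delta_\eps$, so its boundary lifts to a single copy of $\Delta_\eps$. The moduli spaces for $\mathcal B$ and for $\Theta_\eps$ therefore coincide. By the lifting theorem of \cite{dr-lifting}, they are regular and compute the Chekanov-Eliashberg algebra of $\Theta_\eps$. Their counts are unchanged by the small perturbation of $J$ that makes it regular for the other short chords of $\Lambda_\eps$.

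Hence $\mathcal B$ is isomorphic to the algebra of $\Theta_\eps$. The unit is a boundary in $\mathcal B$, and so also in $\alg^0(\Lambda_\eps)$. This proves Theorem~\ref{thm:vanishing}. \qed

\end{document}
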